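\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CH}{\mathbb{C}\mathrm{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\title{Critical sets of the perimeter in complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a set of finite perimeter and finite volume in $\CH^n$, $n\ge2$, with
constant distributional mean curvature is a finite union of disjoint geodesic balls of
equal radius. No regularity, stability or Hopf condition is assumed. We also prove a
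bubbling theorem for smooth domains with almost constant mean curvature. Both results
follow from a sharp weighted inequality, which a Minkowski formula turns into an
equality on critical sets. The inequality comes from a Pohozaev type identity and an
elliptic equation with a gradient constraint.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\CH^n$, $n\ge2$, have holomorphic sectional curvature $-4$. We study the sets
$\Omega\subset M$ of finite perimeter and finite positive volume such that, for some
constant $H$,
\begin{equation}\label{cmc}
\int_{\partial^*\Omega}\dv_{\partial^*\Omega}V=H\int_{\partial^*\Omega}V\cdot N
\qquad\text{for all vector fields }V\in C^1_c .
\end{equation}
Here $N$ is the outer normal to the reduced boundary. These sets are the critical points
of the perimeter at fixed volume. In Euclidean and real hyperbolic space, Alexandrov's
theorem \cite{A} says that the smooth connected ones are balls. Without smoothness they
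are finite unions of equal balls, by Delgadino and Maggi \cite{DM} in the first case and by
Maggi and Santilli \cite{MS} in the second. In $\CH^n$ there are no reflections in
hypersurfaces and spheres are not umbilic. Already the smooth case is recorded as an open
problem by X.~Wang \cite{Wa}.

In this paper we classify all solutions of \eqref{cmc}. A geodesic sphere of radius $r$
has mean curvature $h(r)=(2n-1)\coth r+\tanh r$, which decreases from $\infty$ to $2n$.
Our main result is the following.

\begin{thm}\label{main}
Let $\Omega\subset\CH^n$, $n\ge2$, be a set of finite perimeter and finite positive
volume that satisfies \eqref{cmc}. Then $H>2n$ and, up to a null set, $\Omega$ is a
finite union of disjoint open geodesic balls of radius $R=h^{-1}(H)$.
\end{thm}

In particular, closed connected embedded hypersurfaces of constant mean curvature in
$\CH^n$ are geodesic spheres. This was proved for Hopf hypersurfaces by Miquel \cite{Mi},
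under a further curvature condition, and by Wang \cite{Wa} without that condition. See
also \cite{FFR} and its erratum. Kalaj \cite{K} has recently shown that isoperimetric
sets, and smooth stable critical domains, are balls. We do not use these results.

Theorem \ref{main} will be deduced from a statement on smooth sets. We write $i$ for the
complex structure, $a\cdot b$ for the metric, and $\langle a,b\rangle=a\cdot b+i\,(a\cdot ib)$.
Fix a convex Busemann function $\frac12\log F$, and let $X$ be its gradient. Set
\[
\tau_H(\Omega)=\int_{\partial^*\Omega}F\bigl(2n+1-|\langle X,N\rangle|^2\bigr)
-(2n+2)H\int_\Omega F .
\]
For bounded $\Omega$, this is the difference of the two sides of \eqref{cmc} with $V=FX$.
Thus $\tau_H$ vanishes on bounded critical sets, and for smooth sets
$\tau_H(\Omega)=\int_{\partial\Omega}(H_{\partial\Omega}-H)\,FX\cdot N$. The factor
$X\cdot N$ changes sign.

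\begin{thm}\label{bubbling}
Let $n\ge 2$, $H>2n$ and $R=h^{-1}(H)$.
\begin{enumerate}
\item[(a)] If $\Omega$ is a bounded smooth open set with $H_{\partial\Omega}\ge H$, then
$\tau_H(\Omega)\ge0$.
\item[(b)] Let $\Omega_j$ be smooth open sets contained in a fixed ball, with
$\liminf_j\min H_{\partial\Omega_j}\ge H$ and $\tau_H(\Omega_j)\to0$. Then a subsequence
converges in measure to a finite, possibly empty, union of disjoint balls of radius $R$.
\end{enumerate}
\end{thm}

Part (b) applies if $H_{\partial\Omega_j}\to H$ uniformly and the perimeters are bounded.
It is a qualitative analogue of the Euclidean theorem of Ciraolo and Maggi \cite{CM}.

Playing a sharp inequality against a Minkowski formula is the strategy of Reilly \cite{R}
and of Montiel and Ros \cite{MR}. In $\CH^n$, however, the formula $\tau_H=0$ involves the
direction of the normal, so a Heintze--Karcher inequality does not suffice. Our
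replacement for Reilly's formula is modelled on the identity of Jerison and Lee
\cite{JL} for the CR Yamabe equation.

The following quantities will be used throughout. Let $t=\tanh R$, so that
$H=(2n-1)/t+t$. Given a function $v$, put
\begin{equation}\label{defs}
\begin{gathered}
Z=\nabla v,\qquad \rho=|Z|,\qquad p=\rho^2,\qquad f=e^{2v},\qquad Q=\sqrt{1-f+fp},\\
E=D^2v-I+Z\otimes Z-iZ\otimes iZ,\qquad \theta=\tr E .
\end{gathered}
\end{equation}
On a ball of radius $R$, the function $v=\log(\cosh r/\cosh R)$ has $E=0$ and $Q=t$. We
shall bound $\tau_H$ from below by integrals of $|E|^2$ and $(t-Q)^2$, for a suitable $v$
vanishing on $\partial\Omega$.

\begin{rem}
The quantity $Q^2$ plays the role of Weinberger's $P$-function \cite{We}, and our
argument needs $Q\le t$. Here the Bochner formula contains the linear term $E(iZ,iZ)$,
which prevents the usual proof by the maximum principle. We therefore impose $Q\le t$ as
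a constraint, by penalization as in Evans \cite{E}. The set where the constraint is
active is ruled by geodesics, like the transport rays of \cite{EG}, and we estimate its
contribution along them.
\end{rem}

\begin{rem}
Every finite union of disjoint open balls of radius $R$ satisfies \eqref{cmc}, even when
some of them are tangent. Horoballs show that the volume must be assumed finite. We
obtain no rate in Theorem \ref{bubbling}(b), and we do not treat the quaternionic and
octonionic hyperbolic spaces.
\end{rem}

\section{Preliminaries and proofs of Theorems \ref{main} and \ref{bubbling}}

The proofs rest on six lemmas. The first two contain the divergence identity and its
sign. The next three construct $v$ and deal with the set where $Q=t$. The last one
approximates critical sets by smooth ones.

We identify bilinear forms with endomorphisms. Recall that $\mathrm{Ric}=-(2n+2)$, and note that
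\begin{equation}\label{der}
\nabla_wX=w-\langle X,w\rangle X,\qquad \nabla_wZ=w-\langle Z,w\rangle Z+Ew,\qquad
\nabla Q=fEZ/Q .
\end{equation}
Besides \eqref{defs}, we use
\begin{gather*}
\zeta=\langle Z,X\rangle,\quad \alpha=Z\cdot X,\quad G=I-\frac{f}{Q^2}Z\otimes Z,\quad
\sigma=\frac{1-Q/t}{f},\quad \chi=\frac{(1-f)(3-f)}2,\\
\kappa=2+Qt,\qquad m=(2n+1)f-\kappa,\qquad T=\tr(GE)+m\sigma .
\end{gather*}
Let $Q_0\in(0,t)$ be a small constant, to be fixed in Lemma \ref{elastic}. Let
$\tilde Q$ be a smooth nondecreasing function of $Q^2$ with $\tilde Q\ge\max(Q,Q_0/2)$,
and $\tilde Q=Q$ for $Q\ge Q_0$. Put
\[
\eta=\tilde Q/t-1=-ef\sigma,\qquad \eta_1=2\,d\eta/d(Q^2).
\]
This defines $e$. For $Q\ge Q_0$ we have $e=1$ and $\eta_1=1/(Qt)$. Finally, let $b$ be the symmetric form
\begin{align*}
b(w,w)={}&(1-\alpha+\eta/f)|w|^2+(w\cdot X)^2-(w\cdot X)(w\cdot Z)+\eta_1(w\cdot Z)^2\\
&+(w\cdot iX)^2+2(w\cdot iX)(w\cdot iZ),
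\end{align*}
and set
\begin{align*}
S&=\tr(bE)+\sigma\bigl[f(\alpha-|\zeta|^2)-e(2n-1+p+2\alpha)-\chi\sigma\bigr],\\
C&=(a\,iZ+fp\,iX)\cdot GE\,iX+2e\,iZ\cdot GE\,i(Z+\rho X)+fp\,X\cdot GEX+U\cdot GEZ,\\
D&=m(\Lambda-\chi\sigma)+2e\kappa p+\chi(2n+2\alpha)-2f(2-f)p,
\end{align*}
where
\begin{gather*}
a=2f+\kappa-2e\rho,\qquad \Lambda=e(1+p)+f(\alpha-|\zeta|^2),\qquad U=c_1X+c_2Z+U',\\
c_1=2e-f,\qquad c_2=(3-f)Q/t-e,\qquad U'=f^2Q^{-2}(p\,\zeta X-|\zeta|^2Z).
\end{gather*}
Observe that $U'\cdot Z=0$.

\begin{lem}\label{identity}
Let $\Omega$ be bounded and smooth, with $H_{\partial\Omega}\ge H$. Let
$v\in W^{2,q}(\Omega)$, $q>2n$, satisfy $v\le0$ and $0<Q\le t$ in $\overline\Omega$, and $v=0$ on
$\partial\Omega$. Then
\[
\int_\Omega\frac{Ff^2}{Q}\,\cI\ge-\tau_H(\Omega),\qquad\text{where}\quad
\cI=TS-\tr(bEGE)+\sigma C-\sigma^2D .
\]
\end{lem}

\begin{proof}
We assume first that $v$ is smooth, and write $Ff^2\cI/Q$ as the divergence of a field
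$Y=Y_1+Y_2+Y_3$.

\emph{Step 1.} We view $M$ as the set of negative lines in $\mathbb C^{n,1}$. A point is
represented by $z$ with $\langle z,z\rangle=-1$, and its tangent space by $z^\perp$. A
skew-Hermitian matrix $\mathcal K$ defines a Killing field $L$ and a function $k$ by
$\mathcal Kz=ikz+L$. Then $\nabla k=2iL$, and $\Theta=\nabla L$ is given by
$\Theta w=(\mathcal Kw)^\perp-ikw$.

Let $\tilde L=L-\frac k2iZ$ and $\nu=fZ/Q$. For every $v$, the following fields are
divergence free (for $J_2$ use $\mathrm{Ric}=-(2n+2)$):
\begin{gather*}
J_1=(\dv\nu)\tilde L-(\dv\tilde L)\nu+\nabla_\nu\tilde L-\nabla_{\tilde L}\nu,
\qquad J_3=i\nabla(Qk),\\
J_2=\Theta\nabla(1-f)+(2n+2)(1-f)L-n\,i\nabla\bigl((1-f)k\bigr).
\end{gather*}
By \eqref{der} we have $\nabla_w\nu=\frac fQ(w+\langle w,Z\rangle Z+GEw)$. Also
$\dv\tilde L=-L\cdot Z$. Hence
\begin{align*}
J_1&=\tfrac fQ\bigl[(\tr(GE)-GE)\tilde L+(2n-1+2p)L+\Theta Z-nk\,iZ-\tfrac k2iEZ\bigr],\\
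J_2&=2(2n+1)(1-f)L-2f(\Theta Z-nk\,iZ),\qquad J_3=-2QL+\tfrac{fk}Q\,iEZ .
\end{align*}
Using $fp=Q^2-1+f$, we find that $J_1+J_2/2t+J_3/2-HL$ equals
\[
j_{\mathcal K}=\frac fQ\Bigl[(T-GE)\tilde L
+\sigma\Bigl(f\,\Theta Z+\frac{f-\kappa}2\,k\,iZ\Bigr)\Bigr].
\]
So $\dv j_{\mathcal K}=0$ for every constant matrix $\mathcal K$.

\emph{Step 2.} We now let $\mathcal K$ depend on the point. Consider the Hermitian matrices
\[
\mathcal O=F\langle\,\cdot\,,z-X\rangle(z-X),\qquad
\mathcal C=f\langle\,\cdot\,,z-Z\rangle(z-Z).
\]
Along horizontal lifts, \eqref{der} gives
$\partial_w(z-Z)=-\langle Z,w\rangle(z-Z)-Ew$. Thus $\partial_w\mathcal C$ is the
derivative of the expression for $\mathcal C$ with respect to $Z$, in the direction $Ew$.
For the same reason $\mathcal O$ is constant.

Take $\mathcal K=\mathcal{OC}-\mathcal{CO}$ and $Y_1=j_{\mathcal K}$. With $g=1-\zeta$,
\begin{gather*}
L=Ff(\bar gZ-gX),\qquad k=-2Ff\,Z\cdot iX,\\
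\Theta w=Ff\bigl(\bar g\langle w,X\rangle Z-g\langle w,Z\rangle X\bigr)-ikw .
\end{gather*}
Let a prime denote the derivative of these expressions with respect to $Z$ in a direction
$w$. Then $k'=-2Ff\,w\cdot iX$ and
\begin{align*}
L'-\tfrac{k'}2iZ&=Ff\bigl[\bar gw+(w\cdot X)(X-Z)+(w\cdot iX)\,i(X+2Z)\bigr],\\
\Theta'Z&=Ff\bigl[\bar g\zeta w+p\langle w,X\rangle X-\zeta\langle X,w\rangle Z
-g\langle Z,w\rangle X+2(w\cdot iX)\,iZ\bigr].
\end{align*}
By Step 1, $\dv Y_1=\sum_l j_{\partial_{e_l}\mathcal K}\cdot e_l$ for an orthonormal basis
$e_l$. Let $b_0$ be the form $b$ without its two terms in $\eta$ and $\eta_1$. Putting
$w=Ee_l$ above and summing, we get
\begin{align*}
\frac{Q\dv Y_1}{Ff^2}={}&T\tr(b_0E)-\tr(b_0EGE)+\sigma(2f+\kappa)E(iX,iZ)\\
&+\sigma f\bigl[(\alpha-|\zeta|^2)\theta+pE(X,X)+pE(iX,iX)-E(X,Z)\bigr].
\end{align*}
We substitute
\begin{equation}\label{theta}
\theta=T-m\sigma+fE(Z,Z)/Q^2 .
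\end{equation}
The last bracket becomes
\[
(\alpha-|\zeta|^2)(T-m\sigma)+p\,X\cdot GEX+p\,iX\cdot GE\,iX+(U'/f-X)\cdot GEZ .
\]

\emph{Step 3.} Let
\[
Y_2=\frac{\eta Ff}{Q}(T-GE)Z=\frac{\eta Ff}{Q}(\theta Z-EZ+m\sigma Z),\qquad
Y_3=-\frac{\chi f^2\sigma^2F}{Q}\,Z .
\]
Bochner's formula gives
\[
\dv\bigl(f(\theta Z-EZ)\bigr)=f\bigl[\theta^2-|E|^2+(2n-1+p)\theta-2E(Z,Z)-2E(iZ,iZ)\bigr].
\]
We also have $fm\sigma/Q=((2n+1)f-2)(1/Q-1/t)+Q-t$ and $Z\cdot GEZ=(1-f)E(Z,Z)/Q^2$. With
\eqref{der} and \eqref{theta}, these yield
\begin{align*}
\frac{Q\dv Y_2}{Ff^2}={}&\frac\eta f\bigl[T\theta-\tr(EGE)\bigr]
+\eta_1\bigl[T\,E(Z,Z)-EZ\cdot GEZ\bigr]+\frac\eta f(2n-1+p+2\alpha)T\\
&+\frac\eta f\bigl[\sigma(m(1+p)+2\kappa p)+(Z-2X)\cdot GEZ-2E(iZ,iZ)\bigr],\\
\frac{Q\dv Y_3}{Ff^2}={}&(3-f)\frac Qt\,\sigma\,Z\cdot GEZ
-\sigma^2\bigl[\chi(2n+2\alpha+T-m\sigma)-2f(2-f)p\bigr].
\end{align*}
Since $\eta/f=-e\sigma$, the three expressions add up to $\cI$.

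\emph{Step 4.} On $\partial\Omega$ we have $f=1$, $\chi=0$, $Z=QN$, $GN=0$ and
$T=Q(H_{\partial\Omega}-H)$. Hence $Y\cdot N=(H_{\partial\Omega}-H)(L+\eta FZ)\cdot N$.
Moreover, since $1+\eta\ge Q/t$,
\[
(L+\eta FZ+FX)\cdot N=FQ\bigl(1+\eta-Q\,X\cdot N+|\langle X,N\rangle|^2\bigr)
\ge FQ\bigl(Q/t-Q^2/4\bigr)>0 .
\]
The divergence theorem gives the claim. For general $v$, approximate it in $W^{2,q}$ by
smooth functions vanishing on $\partial\Omega$. The computation only requires $Q>0$ and,
on the boundary, $Z=QN$ with $Q\le1$.
\end{proof}

From now on, $\delta$ and $K$ denote positive constants. Unless we say otherwise they
depend only on $n$ and $t$, locally uniformly in $t\in(0,1)$. If $v\le0$ and $Q\le t$, then
\begin{equation}\label{range}
1-t^2\le f\le1,\qquad \rho\le1-f+f\rho\le Q,\qquad 0\le\sigma\le1-\rho,\qquad 0\le G\le I .
\end{equation}

\begin{lem}\label{elastic}
If $Q_0$ is small enough, then, whenever $v\le0$ and $0<Q\le t$, we have $b\ge\delta I$ and
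\[
\cI\le TS-\delta\bigl(|G^{1/2}E|^2+\sigma^2\bigr).
\]
\end{lem}

\begin{proof}
By \eqref{range}, $1-\rho+\eta/f\ge(\tilde Q/t-Q)/f\ge\delta_0:=(1/t-1)Q_0/2$. The vectors
$i(Z\pm\rho X)$ are orthogonal, with squared lengths $2\rho(\rho\pm\alpha)$. Bessel's
inequality then gives
\[
(\rho-\alpha)|w|^2+2(w\cdot iX)(w\cdot iZ)\ge\bigl(w\cdot i(Z+\rho X)\bigr)^2/(\rho+\alpha),
\]
where the right side is read as $0$ if $\rho+\alpha=0$.

Suppose that $Q\le Q_0$. Then $b\ge(\delta_0-Q_0^2/4)I$, while
$|C|\le KQ_0|G^{1/2}E|$ and $D\ge2n-1-KQ_0$. So the claim holds in this range if $Q_0$ is small.

Suppose now that $Q\ge Q_0$, so that $e=1$ and $\eta_1\ge1/Q$. We have
\[
b(w,w)\ge\delta_0|w|^2+(w\cdot iX)^2+\frac{(w\cdot i(Z+\rho X))^2}{\rho+\alpha}
+\frac{(w\cdot(Z-\frac Q2X))^2}Q+\frac34(w\cdot X)^2 .
\]
Write $|w|_G^2=w\cdot Gw$. Completing squares,
\[
\sigma C-\tr(bEGE)\le-\delta_0|G^{1/2}E|^2+\sigma^2(C_1+C_2+C_3),
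\]
where
\[
C_1=\tfrac p4(a^2+2af\alpha+f^2p),\qquad C_2=p(\rho+\alpha),\qquad
C_3=\tfrac Q4|U|_G^2+\tfrac13|fpX+\tfrac Q2U|_G^2 .
\]
It remains to bound $\Gamma=D-C_1-C_2-C_3$ below by a positive constant. Since
$\Lambda\ge0$ and $f\sigma\le1$, $D$ is nondecreasing in $n$. We may therefore take $n=2$.

We first simplify the four terms. We have $0\le3-\kappa\le f(1-p)$. If $m>0$ then
$\chi\le1$. Also $(5f-3)_+\chi\le\epsilon:=\min(\frac14,\frac5{12}f)$. Hence
$m\chi\sigma\le(\epsilon+3-\kappa)(1-\rho)$, and
\begin{equation}\label{D}
\begin{split}
D\ge{}&(5f-3)\Lambda+6p+\chi(4+2\alpha)-2f(2-f)p-\epsilon(1-\rho)\\
&+(3-\kappa)\bigl(\rho-p+f\alpha-f|\zeta|^2\bigr).
\end{split}
\end{equation}
Since $2f\le a\le2f+3-2\rho$, we may replace $a$ by $2f+3-2\rho$ in $C_1$. Next, put
$\omega=(1-f)/Q^2\le1$ and $l=2c_1+fp\le4-f$. Then $GZ=\omega Z$ and $-1\le c_2\le c_1=2-f$.
From $f/Q^2\le1/p$ we get $|U'|^2\le f^2p/4$ and $U'\cdot X\le f(\rho+\alpha)/4$. Therefore
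\begin{equation}\label{C3}
3C_3\le c_1^2+\bigl(2f+\tfrac14f^2\bigr)p+\tfrac14fl(\rho+\alpha)+Q\omega c_2(l\alpha+c_2p).
\end{equation}
Regard $|\zeta|^2\in[0,p]$ as an independent parameter. The resulting lower bound for
$\Gamma$ is affine in $\alpha$, so it suffices to evaluate it at $\alpha=\pm\rho$.

\emph{The case $\alpha=\rho$.} The last term of \eqref{D} is nonnegative, and
\[
(5f-3)\Lambda\ge(5f-3)(1+p)-(3-5f)_+f\rho .
\]
By convexity of $(3+2f-(2-f)\rho)^2$ in $\rho$,
\[
C_1+C_2\le\tfrac p4(9+6f+9f^2)+\tfrac14f(1-\rho)\rho(6-5f).
\]
We have $Q\omega\le1-f\rho$ and $c_2(l+c_2\rho)\le c_1(l+c_1)\le12-8f$. So \eqref{C3} gives
\[
C_3\le\tfrac43+\tfrac14f^2p-\tfrac13f(1-\rho)(4-f+2\rho)+(4-\tfrac83f)(\rho-fp).
\]
The terms with the factor $f(1-\rho)$, together with $-\epsilon(1-\rho)$, make a nonnegative
contribution to $\Gamma$, because
$\frac13(4-f+2\rho)-\frac14\rho(6-5f)\ge\frac5{12}$ for $f,\rho\in[0,1]$. Hence
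$\Gamma\ge\beta_0+\beta_1\rho+\beta_2\rho^2$, with
\begin{gather*}
\beta_0=\tfrac53-3f+2f^2\ge\tfrac12,\qquad
\beta_2=\tfrac34+\tfrac72f-\tfrac{19}6f^2\le\tfrac74,\\
\beta_0+\beta_1+\beta_2=\tfrac{17}{12}-\tfrac56f-\tfrac16f^2-(3-5f)_+f\ge\tfrac5{12}.
\end{gather*}
It follows that
\[
\Gamma\ge\tfrac12(1-\rho)+\tfrac5{12}\rho-\tfrac74\rho(1-\rho)
=\tfrac12-\tfrac{11}6\rho+\tfrac74\rho^2,
\]
and this polynomial has negative discriminant.

\emph{The case $\alpha=-\rho$.} Now $C_2=0$ and
$(5f-3)\Lambda\ge(5f-3)(1+p)-2f^2(\rho+p)$. Moreover
\[
C_1\le\frac p4\bigl(3+2f-(2+f)\rho\bigr)^2\le\frac{(3+2f)^3}{27(2+f)}\,\rho
\le\Bigl(\frac{11}{20}+f\Bigr)\rho ,
\]
where the last step uses convexity in $f$.

The last term of \eqref{D} is at least $-2fp(1-p)\ge-f/2$. The last term of \eqref{C3} is
nonpositive unless $c_2<0$. If $c_2<0$, then $\rho\le Q<\frac12$, $f>\frac34$ and
$|c_2|\le1-2Q$. That term then contributes at most $\frac53Q^2(1-2Q)\le\frac5{81}\le\frac f8$ to
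$C_3$, while $2fp(1-p)\le\frac38f$. So the two terms together always cost at most $f/2$.

Put $\varpi=f(1-f)\in[0,\frac14]$, so that $f\le1-\varpi$. Using $\epsilon\le\frac14$ and
$2f+\frac14f^2\le\frac94f$, and collecting terms, we obtain
\[
\Gamma\ge\tfrac{11}{12}-\tfrac76\varpi-\bigl(\tfrac{33}{10}-3\varpi\bigr)\rho+3\rho^2 .
\]
This is affine in $\varpi$. For $\varpi=0$ and $\varpi=\frac14$ it equals
$\frac{11}{12}-\frac{33}{10}\rho+3\rho^2$ and $\frac58-\frac{51}{20}\rho+3\rho^2$. Both have
negative discriminant.
\end{proof}

We can now choose the equation. Let $\psi$ be a smooth function of $Q^2$ with values in
$[0,1]$, equal to $0$ for $Q\le Q_0/2$ and to $1$ for $Q\ge Q_0$. For a small $\mu>0$, let
\[
\cF[v]=\psi\,\bigl(T+\mu fE(Z,Z)/Q^2\bigr)+(1-\psi)S .
\]
This is a uniformly elliptic quasilinear operator whose principal coefficients are smooth in $(x,v,Z)$.

If $\cF[v]=0$, then either $S=0$ or $TS\le-\mu fE(Z,Z)S/Q^2$. Put $\hat Z=Z/\rho$. All
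entries of $E$ other than $E(\hat Z,\hat Z)$ are bounded by $|G^{1/2}E|$. Hence
$S=b(\hat Z,\hat Z)E(\hat Z,\hat Z)+O(|G^{1/2}E|+\sigma)$, and
$TS\le K\mu(|G^{1/2}E|^2+\sigma^2)$. We fix $\mu$ so small that Lemma \ref{elastic} gives
\begin{equation}\label{good}
\cI\le-\delta\bigl(|G^{1/2}E|^2+\sigma^2\bigr)\qquad\text{where }\cF[v]=0,\ v\le0,\ 0<Q\le t .
\end{equation}

A \emph{ray} of a $1$-Lipschitz function $u$ is a unit speed geodesic
$\gamma\colon[0,\ell]\to M$, $\ell>0$, with $u(\gamma(s))=u(\gamma(0))+s$. If $u$ is twice
differentiable at $x=\gamma(0)$, then $\gamma'(0)=\nabla u(x)$ lies in the kernel of
$D^2u(x)$. For $\varepsilon\ge0$, let $A_\varepsilon(s)$ solve the Riccati equation of
parallel hypersurfaces along $\gamma$, with initial value
$D^2u(x)|_{\gamma'^\perp}+\varepsilon I$. Write $A=A_0$. Then
\begin{equation}\label{ric}
(\tr A_\varepsilon)'=2n+2-|A_\varepsilon|^2\le2n+2 .
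\end{equation}

\begin{lem}\label{transport}
For $\varepsilon>0$, $A_\varepsilon$ exists on $[0,\ell]$. For $0<s\le\ell$, the function
$u$ is touched from above at $\gamma(s)$ by a smooth function $\varphi$ with
$|\nabla\varphi|\equiv1$ and $D^2\varphi(\gamma(s))=A_\varepsilon(s)\oplus0$. If
$\tr A_\varepsilon(\ell)\ge c$ for all $\varepsilon>0$, then $A$ exists on $[0,\ell]$ and
$\tr A(\ell)\ge c$.
\end{lem}

\begin{proof}
Take a hypersurface through $x$ with normal $\gamma'(0)$ and shape operator
$A_\varepsilon(0)$. On it, $u\le u(x)$ near $x$. Before the first focal point, $u(x)$ plus
the distance along its normal geodesics is a function $\varphi$ as in the statement.

Since $u\ge u(\gamma(\ell))-\dist(\cdot,\gamma(\ell))$, with equality on $\gamma$,
$A_\varepsilon(s)$ is locally bounded below for $s<\ell$. So there is no focal point before
$\ell$. The first focal time is strictly increasing in $\varepsilon$, so there is none at
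$\ell$ either.

Finally, $A_\varepsilon$ decreases as $\varepsilon\downarrow0$. If
$\tr A_\varepsilon(\ell)\ge c$, then \eqref{ric} keeps it bounded, and it converges to $A$.
\end{proof}

\begin{lem}\label{existence}
Let $\Omega$ be bounded and smooth, with $H_{\partial\Omega}>H$. There is a function
$v\le0$, lying in $W^{2,q}(\Omega)$ for all $q<\infty$, with $v=0$ on $\partial\Omega$ and
$0<Q\le t$ in $\overline\Omega$, that has the following properties.
\begin{enumerate}
\item[(i)] $\cF[v]=0$ a.e.\ outside the set $\cP=\{Q=t,\ \theta<0\}$.
\item[(ii)] If $B_{2r}(x)\subset\Omega$, the norm of $v$ in $W^{2,q}(B_r(x))$ is bounded in
terms of $n,t,q,r$ only, locally uniformly in $t$.
\item[(iii)] Define $u$ by $\cosh u=e^v\cosh R$ in $\Omega$, and $u=R$ outside. Then $u$ is
positive and $1$-Lipschitz. Almost every $x\in\cP$ is the origin of a ray. On the maximal
ray $[0,\ell(x)]$, the solution $A$ exists and $\tr A(\ell(x))\ge h(u(x)+\ell(x))$.
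\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $P=Q^2$ and $\pi_\varepsilon=\varepsilon^{-3}(P-t^2)_+^3$. Where $v>0$, we
replace $f$ by $1$ in all coefficients. For $\vartheta\in[0,1]$, we estimate the
$C^{2,\beta}$ solutions of
\begin{equation}\label{pen}
\vartheta\cF[v]+(1-\vartheta)\Delta v+\pi_\varepsilon=0\ \text{ in }\Omega,\qquad
v=0\ \text{ on }\partial\Omega .
\end{equation}

Where $Q$ is small, $\cF[v]=S$ is $\tr(bD^2v)$ minus a positive quantity. There $v$ is a
subsolution of a linear elliptic equation, so the strong maximum principle gives $v\le0$.

At an interior minimum of $v$ we have $P=1-f$. If $P>t^2$ there, then
$\cF[v]\ge-2n-(2n+1)/t$, so $\pi_\varepsilon\le K$. Thus $f\ge(1-t^2)/2$ in $\Omega$ for small
$\varepsilon$.

In the set $\{P>t^2\}$ the solution is smooth, and \eqref{pen} reads
\[
\tr(\mathsf aD^2v)+\mathsf h(v,p)+\pi_\varepsilon=0,\qquad
\mathsf a=I-\vartheta(1-\mu)fZ\otimes Z/P .
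\]
Here $\mu I\le\mathsf a\le I$, $|\mathsf h|+|\mathsf h_v|\le KP$ and $|\mathsf h_p|\le K$. We
differentiate along $Z$, and use $\nabla_ZZ=(1-p)Z+\nabla P/2f$. This gives
\begin{equation}\label{bern}
\begin{split}
\frac{\tr(\mathsf aD^2P)}{2f}+Z\cdot\nabla\pi_\varepsilon
&\ge\mu|D^2v|^2-K(|D^2v|+P)(P+|\nabla P|)\\
&\ge\delta\pi_\varepsilon^2-K(P^2+|\nabla P|^2).
\end{split}
\end{equation}
So $\pi_\varepsilon\le KP$ at an interior maximum of $P$. At a boundary maximum with $P>t^2$
we have $D^2v(N,N)\ge1-p$. Since $H_{\partial\Omega}>0$, this gives
$\tr(\mathsf aD^2v)\ge-p$, and again $\pi_\varepsilon\le KP$. Hence, for small $\varepsilon$,
\[
P\le t^2+K\varepsilon\qquad\text{and}\qquad\pi_\varepsilon\le K\qquad\text{in }\Omega .
\]

Thus $v$ and $\nabla v$ are bounded, and so are the lower order terms of \eqref{pen}. The
H\"older gradient estimates for quasilinear equations \cite[Theorems 13.6 and 13.7]{GT} and the
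linear $L^q$ theory \cite[Chapter 9]{GT} give $W^{2,q}$ bounds independent of
$\varepsilon$ and $\vartheta$. The interior bounds are as in (ii). By the maximum principle,
$\Delta v+\vartheta\pi_\varepsilon=0$ has only the zero solution. The Leray--Schauder theorem
therefore gives a solution $v_\varepsilon$ of \eqref{pen} with $\vartheta=1$.

\emph{Step 2.} Along a subsequence, $v_\varepsilon\to v$ in $C^1(\overline\Omega)$ and weakly
in $W^{2,q}$. Then $Q\le t$, $\cF[v]\le0$ a.e., and $\cF[v]=0$ in $\{Q<t\}$. On $\{Q=t\}$
we have $EZ=0$ and $\cF[v]=\theta$ a.e. This proves (i) and (ii).

If $Q$ vanished at a point, then $v=0$ and $Z=0$ there, and $v$ would be a strict
subsolution nearby. The strong maximum principle and Hopf's lemma exclude this.

The condition $Q\le t$ says that $u$ is well defined and $1$-Lipschitz. Comparison with a
largest inscribed ball shows that $\Omega$ has inradius less than $R$. So $\inf u>0$. We
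have $Z=\tanh u\,\nabla u$, and $Q=t$ exactly where $|\nabla u|=1$.

\emph{Step 3.} Let $\bar\pi$ be the upper relaxed limit of $\pi_\varepsilon$, that is, the
largest possible limit along points $x_\varepsilon\to x$. It is bounded and upper
semicontinuous. It vanishes in $\{Q<t\}$ and is positive a.e.\ in $\cP$. Moreover
$\cF[v]\ge-\bar\pi$ in the viscosity sense.

Suppose that $\varphi$ is smooth and $\bar\pi-\varphi$ has a local maximum at a point of
$\Omega$ where $\bar\pi>0$. We claim that
\begin{equation}\label{visc}
Z\cdot\nabla\varphi\ge-K\quad\text{at that point.}
\end{equation}
We may assume that the maximum is strict. At the nearby maxima of
$\pi_\varepsilon-\varphi$, the relation $P=t^2+\varepsilon\pi_\varepsilon^{1/3}$ gives
$\nabla P=O(\varepsilon)$ and $D^2P\le O(\varepsilon)$. So \eqref{visc} follows from \eqref{bern}.

Next we show that a ray starts at each $x\in\Omega$ with $\bar\pi(x)>0$. Choose $\lambda$
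with $\lambda\tanh(\inf u)>K$. Then choose $r$ with $\lambda r<\bar\pi(x)$ and
$\overline{B_r(x)}\subset\Omega$. If no ray starts at $x$, then $u-u(x)<r$ on
$\partial B_r(x)$. Consider
\[
\varphi=\lambda'\sqrt{\dist(x,\cdot)^2+\varepsilon^2}-(\lambda'+\lambda)(w-u(x))+\lambda r .
\]
Here $\lambda'$ is large, and afterwards $\varepsilon$ is taken small and $w$ smooth and
$C^1$-close to $u$. Up to an arbitrarily small error, $\varphi\ge0$ in $B_r(x)$,
$\varphi(x)=\lambda r$, and $\nabla u\cdot\nabla\varphi\le-\lambda$ on $\{Q=t\}$. Also
$\varphi>\bar\pi$ on $\partial B_r(x)$. So $\bar\pi-\varphi$ has an interior maximum where
$\bar\pi>0$, and this contradicts \eqref{visc}.

Since $u\in C^1(\Omega)$, a maximal ray therefore ends either on $\partial\Omega$ or at a point where
$\bar\pi=0$. Let $\varphi$ be the test function of Lemma \ref{transport} at that endpoint.
In the first case, $\{\varphi<R\}$ touches $\partial\Omega$ from inside, so
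$\tr A_\varepsilon(\ell)\ge H=h(R)$. In the second case, $\log(\cosh\varphi/\cosh R)$
touches $v$ from above. For this function $\cF=\tanh\varphi\,(\Delta\varphi-h(\varphi))$, so
$\tr A_\varepsilon(\ell)\ge h(u(x)+\ell)$. Lemma \ref{transport} gives (iii).
\end{proof}

\begin{lem}\label{plastic}
Let $v$ be as in Lemma \ref{existence}. On $\cP$, put $\xi=iZ/\rho$ and $y=E(\xi,\xi)$. Then
\[
t^2y\le\theta<0\ \text{ a.e.\ in }\cP,\qquad\text{and}\qquad\int_{\cP}Ff^2\,\cI\le0 .
\]
\end{lem}

\begin{proof}
In this proof the constants may depend on $\Omega$.

\emph{Step 1.} Fix a ray as in Lemma \ref{existence}(iii), and let $r=u(x)+s$. Let $B(s)$ be
$A(s)$ minus the shape operator of a sphere of radius $r$. The latter equals $2\coth2r$ on
$\xi=i\gamma'$, and $\coth r$ on $\{\gamma',\xi\}^\perp$. We write $\tr_h$ for the trace on
this last space. Along the ray, $\rho=\tanh r$ and $f=\cosh^2r/\cosh^2R$. We put
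$E=\rho B$, which agrees with \eqref{defs} at $s=0$, and define $\theta$ and $y$
accordingly. The Riccati equation gives
\begin{gather}
(\sinh^2r\,\tr_hB)'\le0,\qquad\bigl(\sinh^2r\cosh^2r\,B(\xi,\xi)\bigr)'\le0,\label{mono}\\
\rho\,(f\theta)'=-f\bigl(|E|^2+(1-p)\theta+2py\bigr).\label{ftheta}
\end{gather}
Since $\tr B(\ell)\ge0$, \eqref{mono} implies $\theta\ge(1-\lambda)y$ at $s=0$, where
$\lambda=\cosh^2u(x)/\cosh^2(u(x)+\ell)\in[1-t^2,1)$. As $\theta<0$, we get $y<0$ and
$\theta\ge t^2y$. From \eqref{ric} we also get $\theta\ge-K(\ell-s)$ on the ray.

\emph{Step 2.} We prove that
\begin{equation}\label{hardy}
\int_{\cP}Ff^2\bigl[(n-1+p+\alpha)\theta^2-2p\theta y\bigr]\le0 .
\end{equation}
Let $\Psi=F\rho f^2\theta_-^2$ on $\cP$. Let $\Psi_x(s)$ be the same expression along the
ray from $x$, with the Riccati value of $\theta$.

The map $\phi_s(x)=\exp_x(s\nabla u(x))$ is injective on $\cP_s=\cP\cap\{\ell>s\}$. It is
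differentiable a.e., with Jacobian $\mathcal J_x(s)=\exp\int_0^s\tr A>0$. By the area
formula, $u$ is twice differentiable at $\phi_s(x)$ for a.e.\ $x\in\cP_s$. By
Lemma \ref{transport}, its Hessian there is at most $A(s)\oplus0$. So whenever
$\Psi_x(s)>0$, we have $\phi_s(x)\in\cP$ and $\Psi(\phi_s(x))\ge\Psi_x(s)$. Therefore
\[
\int_{\cP_s}\frac{\Psi_x(s)\mathcal J_x(s)-\Psi_x(0)}s\le\frac1s\int_{\cP\setminus\cP_s}\Psi\le Ks .
\]
Along the ray, $\rho\tr A=\theta+2n-1+p$, $\rho'=1-p$ and $\rho F'=2\alpha F$. So by
\eqref{ftheta}, wherever $\theta<0$,
\[
(\Psi_x\mathcal J_x)'=2Ff^2\mathcal J_x\bigl[(n-1+p+\alpha)\theta^2-2p\theta y
+\tfrac12\theta^3-\theta|E|^2\bigr].
\]
This is bounded below uniformly, so Fatou's lemma applies as $s\to0$. At $s=0$ we have
$|E|^2\ge y^2\ge\theta^2$, so the sum of the two cubic terms is nonnegative. This proves
\eqref{hardy}.

\emph{Step 3.} On $\cP$ we have $\sigma=\eta=0$ and $EZ=0$. Hence
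$\cI=\theta\tr(bE)-\tr(bE^2)$. Let $E_h$ be the restriction of $E$ to $\{Z,\xi\}^\perp$, and
let $X'$ be the projection of $X$ on that space. Put
\[
\hat\zeta=\zeta/\rho,\qquad E_1=E-\theta\,\xi\otimes\xi,\qquad
\Pi=E(X',X')+E(iX',iX').
\]
We have $\tr E_h=\theta-y$ and $b(\xi,\xi)=1+\alpha+|\hat\zeta|^2$. Expanding, we find
\begin{equation}\label{Ip}
\cI=\theta\Pi+(2+|\hat\zeta|^2)\,\theta(\theta-y)-\tr(bE_1^2),\qquad
\text{with }\theta(\theta-y)\le0 .
\end{equation}
If $n=2$, then $\Pi=|X'|^2(\theta-y)$. So $\cI\le0$, and the proof is complete.

Let $n\ge3$. For $w=w_h+w_0\xi\perp Z$ and $\omega=\langle w_h,X'\rangle$, we have
\[
b(w,w)=(1-\alpha)|w_h|^2+|\omega|^2+2w_0\,\mathrm{Re}\bigl(i(\hat\zeta+\rho)\bar\omega\bigr)
+(1+\alpha+|\hat\zeta|^2)w_0^2 .
\]
We minimize in $w_0$, and use $|X'|^2\le1-\alpha^2$. This gives
\[
b(w,w)\ge(1-\alpha)|w_h|^2-\frac{\alpha_+}{1+\alpha_+}|\omega|^2
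\ge(1-\alpha)(1-\alpha_+)|w_h|^2 .
\]
Since $|\Pi|\le\sqrt2\,(1-\alpha^2)|E_h|$, it follows that
\[
\theta\Pi-\tr(bE_1^2)\le\frac{(1-\alpha^2)^2\,\theta^2}{2(1-\alpha)(1-\alpha_+)}
\le(1+\alpha)\theta^2 .
\]
By \eqref{Ip}, and because $n\ge3$ and $\theta y\ge\theta^2$,
\[
\cI\le(3+\alpha)\theta^2-2\theta y\le(n-1+p+\alpha)\theta^2-2p\theta y .
\]
We conclude by \eqref{hardy}.
\end{proof}

We turn to the sets of Theorem \ref{main}. By the monotonicity formula and Allard's theorem
\cite{Al} (see \cite[Section 2.4]{DM} and \cite{MS}), such a set is equivalent to a bounded
open set $\Omega$ with two properties. First, $\partial^*\Omega$ is a smooth hypersurface of
mean curvature $H$, relatively open in $\partial\Omega$. Second,
$\partial\Omega\setminus\partial^*\Omega$ is $\mathcal H^{2n-1}$-null.

We shall also use the maximum principle for varifolds of bounded mean curvature
\cite{Wh}. It says that if a smooth open set disjoint from $\partial\Omega$ touches
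$\partial\Omega$ at a point, then its mean curvature there is at least $-|H|$.

In the next lemma, the treatment of the singular set follows the idea of \cite{DM}. The
smoothing relies on the convexity of a condition on partial traces of the Hessian, as in \cite{HL}.

\begin{lem}\label{approx}
Let $\Omega$ be as in Theorem \ref{main}. Then $H>2n$, and there are smooth open sets
$\Omega_j\Subset\Omega$ such that $|\Omega\setminus\Omega_j|\to0$,
$\Per(\Omega_j)\to\Per(\Omega)$ and $\liminf_j\min H_{\partial\Omega_j}\ge H$.
\end{lem}

\begin{proof}
From $\tau_H(\Omega)=0$ we get $H>0$ and
$2n\int_{\partial^*\Omega}F\le H\int_{\partial^*\Omega}F\,X\cdot N$. We cannot have $X\cdot N=1$
a.e., because $F^{-n-1}X$ has negative divergence. Hence $H>2n$.

Let $d=\dist(\cdot,M\setminus\Omega)$ and $u=-d$. The function $u$ is locally semiconvex in
$\Omega$. Almost every $x\in\Omega$ is a point of twice differentiability, and is joined by a
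ray to a unique nearest point $\Phi(x)\in\partial\Omega$.

By the maximum principle just quoted, the test functions of Lemma \ref{transport} satisfy
$\tr A_\varepsilon(\ell)\ge-H$, where $\ell=d(x)$. So $A$ exists on the closed ray. This means
that the map $(\Phi,d)\colon\Omega\to M\times\mathbb R$ has an injective approximate
differential a.e. By the area formula, it pulls the $\mathcal H^{2n}$-null set
$(\partial\Omega\setminus\partial^*\Omega)\times\mathbb R$ back to a null set. Thus
$\Phi(x)\in\partial^*\Omega$ for a.e.\ $x$, and then $\tr A(\ell)\ge H$. By \eqref{ric},
\begin{equation}\label{layer}
\Delta u\ge H-(2n+2)d\ \text{ a.e.\ in }\Omega,\qquad
|\{0<d<s\}|\le s\Per(\Omega)\ \text{ for }s\le\tfrac12 .
\end{equation}
The second inequality holds because the normal exponential map of $\partial^*\Omega$ has
Jacobian at most $1$ along these rays.

Fix a small $s>0$, and let $H_s=H-(4n+4)s$. In $\{s^2/2<d<2s\}$ we have $D^2u\ge-K_s$ for
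some constant $K_s$. Let $W=e^{\lambda u}$, with $\lambda=H+2nK_s$. Almost everywhere in this set,
$D^2W/|\nabla W|=D^2u+\lambda\nabla u\otimes\nabla u$. If $\lambda$ is the largest eigenvalue
of this form, the sum of the others is $\Delta u\ge H_s$. If it is not, the sum of the
$2n-1$ smallest eigenvalues is at least $\lambda-2nK_s=H$. So in both cases
\begin{equation}\label{psh}
\text{the trace of $D^2W$ on every hyperplane is at least $H_s|\nabla W|$.}
\end{equation}

Let $W_\varepsilon$ be the average of $W\circ g$ over isometries $g$ close to the identity,
with a smooth weight. The condition \eqref{psh} is convex and invariant under isometries,
and the singular part of $D^2W$ is nonnegative. So the smooth function $W_\varepsilon$
satisfies \eqref{psh} near $\{s^2\le d\le s\}$.

Put $u_\varepsilon=\lambda^{-1}\log W_\varepsilon$. For small $\varepsilon$ and every regular
value $c\in(-s,-s^2)$, the set $\{u_\varepsilon<c\}$ has mean curvature at least $H_s$. As
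$\varepsilon\to0$, $u_\varepsilon\to u$ uniformly and in $W^{1,1}$. By the coarea formula and
\eqref{layer}, we can choose $\varepsilon$ and $c$ so that this set has perimeter at most
$\Per(\Omega)/(1-s)+s$. We let $s\to0$ and use the lower semicontinuity of the perimeter.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem \ref{bubbling}]
Suppose first that $H_{\partial\Omega}>H$, and take $v$ from Lemma \ref{existence}. Since $Q=t$
on $\cP$, Lemmas \ref{identity} and \ref{plastic} together with \eqref{good} give
\begin{equation}\label{key}
\tau_H(\Omega)\ge\delta\int_{\Omega\setminus\cP}F\bigl(|G^{1/2}E|^2+\sigma^2\bigr).
\end{equation}
Applying this with $H'<H$ and letting $H'\uparrow H$ proves (a).

For (b), choose $H_j<\min H_{\partial\Omega_j}$ with $H_j\to H$. Then
$\tau_{H_j}(\Omega_j)\to0$, and the perimeters of the $\Omega_j$ are bounded. Let
$v_j,u_j,\cP_j$ be given by Lemma \ref{existence} for $\Omega_j$ and $H_j$. Along a
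subsequence, $u_j\to u$ and $d_j=\dist(\cdot,M\setminus\Omega_j)\to d$ uniformly.

Let $\Omega_\infty=\{d>0\}$. The volume bound in \eqref{layer} also holds for the smooth sets
$\Omega_j$, for the same reason. So $\Omega_j\to\Omega_\infty$ in measure. Outside
$\Omega_\infty$ we have $u=R$.

By Lemma \ref{existence}(ii), $v_j\to v$ in $C^1_{\rm loc}(\Omega_\infty)$ and weakly in
$W^{2,q}_{\rm loc}(\Omega_\infty)$. Since $\sigma_j=0$ on $\cP_j$, \eqref{key} gives $Q\equiv t$ in
$\Omega_\infty$. At an interior zero of $v$ we would have $Q=0$. Hence $v<0$ in
$\Omega_\infty$, that is, $\Omega_\infty=\{u<R\}$, and $G$ is positive definite there.

By \eqref{key} again, $E_j\mathbf 1_{\Omega_j\setminus\cP_j}\to0$ in
$L^2_{\rm loc}(\Omega_\infty)$. On $\cP_j$ we have the first inequality of
Lemma \ref{plastic}, which is linear in $E_j$. Passing to the weak limit, we obtain
\begin{equation}\label{limit}
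p\,\theta\ge t^2E(iZ,iZ)\qquad\text{a.e.\ in }\Omega_\infty .
\end{equation}

In the open set $\{0<u<R\}$, the function $u$ is $C^1$ and $|\nabla u|=1$. Following
$-\nabla u$ from a point $x$ of this set, we reach a zero $c(x)$ of $u$ after time $u(x)$.
So $u\le\dist(\cdot,c(x))$, with equality at $x$. Thus $E\le0$ a.e.\ in $\{0<u<R\}$, and
in particular $E(iZ,iZ)\ge p\theta$. Since $t<1$, \eqref{limit} forces $\theta=0$, and so $E=0$.

By Step 2 in the proof of Lemma \ref{identity}, the matrix $\mathcal C$ is then locally
constant in $\{0<u<R\}$. Its image is the line through $z-Z$, which is the point $c(x)$. So
on each component of $\{0<u<R\}$ we have $u=\dist(\cdot,c)$ for a fixed $c$. The component
is open and closed in $B_R(c)\setminus\{c\}$, and hence equals it. There are finitely many
components, since the volume is finite. The zeros of $u$ other than the centers form an
open and closed bounded set, which must be empty. Therefore $\Omega_\infty$ is a finite
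union of disjoint balls of radius $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{approx}, $H>2n$. Let $\Omega_j$ be the sets given by that lemma. Their
perimeters converge to that of $\Omega$. So Reshetnyak's continuity theorem
\cite[Theorem 2.39]{AFP} gives $\tau_H(\Omega_j)\to\tau_H(\Omega)$, and this limit is zero by
\eqref{cmc}. By Theorem \ref{bubbling}(b), $\Omega$ agrees up to a null set with a finite
union of disjoint balls of radius $R$.
\end{proof}

\end{document}
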